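\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\rmL}{\mathrm{L}}
\newcommand{\rmR}{\mathrm{R}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\title{The joint law of CLE percolation interfaces and its application to Potts domain walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
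Coloring the loops of a non-simple conformal loop ensemble (CLE) independently gives the continuum model for the spin clusters of the critical Potts model. With two colors, the interface is known to be a Schramm--Loewner evolution. With three or more colors several interfaces coexist, and we determine their joint law. They are flow lines of a single Gaussian free field, with angles given explicitly by the color probabilities, and they cut a quantum wedge into independent quantum wedges. As an application, we prove in the continuum the formula of Dubail, Jacobsen and Saleur (2010) for the free-boundary exponents of any number of thin and thick Potts domain walls. We also confirm their first bulk exponent for thin walls: in the three-state model, two interfaces of different colors touch on a set of dimension $19/20$. The proof rests on a cancellation property of conformal welding.
\end{abstract}

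\section{Introduction}

The spin clusters of the critical $Q$-state Potts model are obtained by coloring the Fortuin--Kasteleyn (FK) clusters independently and merging neighbors of equal color. In the continuum, the FK clusters are replaced by the loops of a conformal loop ensemble $\CLE_{\kappa'}$ with $\kappa'\in(4,8)$. Miller, Sheffield and Werner~\cite{MSW17,MSW21} showed that the interface between one color and all the others is a Schramm--Loewner evolution $\SLE_\kappa(\rho_1;\rho_2)$ with $\kappa=16/\kappa'$. This describes the clusters of any single color. For $Q>2$, it does not say how the clusters of two different colors lie relative to each other.

Dubail, Jacobsen and Saleur~\cite{DJS10a,DJS10b} made a precise prediction on this question. They call the wall between two neighboring spin clusters \emph{thin} if the colors differ and \emph{thick} if they agree. From transfer matrix computations they conjectured that $\ell_1$ thin and $\ell_2$ thick walls have conformal weight
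\begin{equation}\label{eq:DJS}
h_{1+2(\ell_1-\ell_2),\,1+4\ell_1}\ \text{ at a free boundary},\qquad h_{\ell_1-\ell_2,\,2\ell_1}\ \text{ in the bulk},
\end{equation}
where $Q=4\cos^2(\frac{\pi\kappa}4)$ and $h_{m,n}=\frac{(4m-\kappa n)^2-(4-\kappa)^2}{16\kappa}$. Thick walls can be studied with two colors. To our knowledge, no exponent involving a thin wall has been derived rigorously for $Q>2$.

In this paper we find the joint law of the interfaces for any number of colors (Theorem~\ref{thm:main}). From it we deduce the entire boundary series in~\eqref{eq:DJS} (Theorem~\ref{thm:crossing}) and the bulk exponent with $(\ell_1,\ell_2)=(2,0)$ (Theorem~\ref{thm:dim}). All statements concern the continuum model. We do not prove the rest of the bulk series.

Our results are related to the work of Ang, Sun and Yu~\cite{ASY25} on the $p$-$\theta$ relation in mating of trees. They match a coin-tossing probability with the angle of a flow line by cutting a Liouville quantum gravity (LQG) surface into quantum wedges, whose weights are linear in the angle, and by describing one of the pieces in two ways. We obtain a similar correspondence for several coins at once.

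We state our results in Section~\ref{subsec:main}, discuss the Potts model in Section~\ref{subsec:potts}, and outline the proof in Section~\ref{subsec:strategy}. Section~\ref{sec:pre} collects the results that we quote. The joint law is obtained in Section~\ref{sec:weld} and the crossing exponents in Section~\ref{sec:exp}.

\subsection{Main results}\label{subsec:main}

Fix $\kappa\in(2,4)$, and set $\kappa'=16/\kappa$, $\gamma=\sqrt\kappa$ and $\chi=\frac2\gamma-\frac\gamma2$. Let $\Gamma$ be a non-nested $\CLE_{\kappa'}$ in the upper half plane $\bbH$. Give each loop an independent uniform label in $[0,1]$. A \emph{color} is a Borel set $S\subset[0,1]$ whose Lebesgue measure $|S|$ lies in $(0,1)$. Two loops are $S$-connected if they are joined by a finite chain of loops with labels in $S$, consecutive loops intersecting. An \emph{$S$-cluster} is the closure of the union of a class of $S$-connected loops.

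For $r\in(0,1)$, let $\eta_r$ be the right boundary of the union of $(-\infty,0]$ and the $[0,r]$-clusters touching it. This is a simple curve from $0$ to $\infty$. Put $\theta_*=\frac{\pi(\kappa-2)}{4-\kappa}$, and define $\theta(r)\in(-\theta_*,\theta_*)$ and $w(r)\in(0,\kappa-2)$ by
\begin{equation}\label{eq:r-theta}
\frac r{1-r}=\frac{\sin((1-\frac\kappa4)(\theta_*-\theta(r)))}{\sin((1-\frac\kappa4)(\theta_*+\theta(r)))},\qquad w(r)=\frac{4-\kappa}{2\pi}\,(\theta_*-\theta(r)).
\end{equation}
The function $w$ is strictly increasing and satisfies $w(r)+w(1-r)=\kappa-2$. We set $w(0)=0$ and $w(1)=\kappa-2$.

\begin{theorem}\label{thm:main}
Let $0=r_0<r_1<\dots<r_n<r_{n+1}=1$. Let $\wh h$ be a Gaussian free field (GFF) on $\bbH$ with boundary values $\pi\chi$ on $(-\infty,0)$ and $-\pi\chi$ on $(0,\infty)$. Then $(\eta_{r_1},\dots,\eta_{r_n})$ has the law of the flow lines of $\wh h$ started from $0$ with angles $\theta(r_1),\dots,\theta(r_n)$.

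Consequently, if independent copies of these curves are drawn in the beads of a $\gamma$-quantum wedge of weight $\kappa-2$, they cut it into independent quantum wedges of weights $w(r_{i+1})-w(r_i)$, $0\le i\le n$.
\end{theorem}

The case $n=1$, including the relation~\eqref{eq:r-theta}, is due to~\cite{MSW17,MSW21}. Replacing $\theta_*$ by $\frac\pi2$ in the first equation of~\eqref{eq:r-theta} gives the $p$-$\theta$ relation of~\cite{ASY25}.

Next let $S_1,\dots,S_\ell$ be colors, any two of which are equal or disjoint. For $0<a<b$, call a cluster \emph{crossing} if it touches both $(0,a)$ and $(b,\infty)$. Crossing clusters of these colors do not cross each other, so they are ordered from $(-\infty,0)$ towards $(a,b)$. Let $P(z)$ be the probability that there exist distinct crossing clusters of colors $S_1,\dots,S_\ell$ in this order. It depends only on $z=a/b$. If the four marked points are the corners of a $1\times L$ rectangle crossed the long way, then $z\asymp e^{-\pi L}$. Here and below, $\asymp$ means that the ratio is bounded above and below by positive constants. Write $w_i=w(|S_i|)$ and
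\begin{equation}\label{eq:def-h}
g_i=\begin{cases}2&\text{if }S_i=S_{i+1},\\ \kappa-2-w_i-w_{i+1}&\text{if }S_i\cap S_{i+1}=\emptyset,\end{cases}
\qquad\quad h(W)=\frac{(W-2)(W+2-\kappa)}{4\kappa}.
\end{equation}

\begin{theorem}\label{thm:crossing}
For $z\in(0,\frac12]$ we have $P(z)\asymp z^{h(W)}$, where
\begin{equation}\label{eq:total}
W=2\kappa-2-w_1-w_\ell+\sum_{i=1}^{\ell-1}(2+g_i).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:dim}
Let $0<r_1<r_2<1$ and $g=w(r_2)-w(r_1)$. Almost surely, the Hausdorff dimension of $\eta_{r_1}\cap\eta_{r_2}\cap\bbH$ is
\[
2-\frac{(2g+\kappa)(2g+8-\kappa)}{8\kappa}.
\]
\end{theorem}

\subsection{Related works and the application to the Potts model}\label{subsec:potts}

For $Q\in[2,4)$, let $\kappa\in[3,4)$ solve $Q=4\cos^2(\frac{\pi\kappa}4)$, and give every color probability $1/Q$. Since $\sin(\frac{3\pi\kappa}4)=(Q-1)\sin(\frac{\pi\kappa}4)$, equation~\eqref{eq:r-theta} gives $w(1/Q)=2-\frac\kappa2$. Given $S_1,\dots,S_\ell$, let $\ell_2$ be the number of indices $i$ with $S_i=S_{i+1}$, and let $\ell_1=\ell-\ell_2$. Thus the first cluster is counted with the thin walls.

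\begin{corollary}\label{cor:potts}
In this setting, $P(z)\asymp z^{h_{1+2(\ell_1-\ell_2),1+4\ell_1}}$. For $Q\in(2,4)$, the interfaces $\eta_{1/Q}$ and $\eta_{1-1/Q}$ of two different colors meet in $\bbH$ on a set of dimension $2-2h_{2,4}$.
\end{corollary}

\begin{proof}
A thin wall has $g_i=2\kappa-6$. So~\eqref{eq:total} gives $2W-\kappa=\kappa-4+(4\kappa-8)\ell_1+8\ell_2$. Now use $h(W)=\frac{(2W-\kappa)^2-(4-\kappa)^2}{16\kappa}$. For the second claim take $g=2\kappa-6$ in Theorem~\ref{thm:dim}.
\end{proof}

For $Q=3$, one crossing cluster has exponent $\frac25$. Two clusters have exponent $\frac{28}{15}$ if their colors differ and $3$ if they agree. The contact dimension is $\frac{19}{20}$.

The closest earlier results concern two colors. Wu~\cite{Wu18} computed the alternating arm exponents of the Ising model. K\"ohler-Schindler and Lehmkuehler~\cite{KL22} computed the polychromatic arm exponents of the two-color fuzzy Potts model, in the bulk and at the boundary. Liu, Sun, Yu and Zhuang~\cite{LSYZ24} found its bulk one-arm exponent using LQG. What is new in Theorem~\ref{thm:crossing} is every sequence in which two consecutive colors are disjoint without being complementary.

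The link with the lattice was developed in~\cite{KL22}, under the assumption that FK loops converge to CLE. That convergence has recently been announced for $1\le Q\le4$ in~\cite{OAI26}. We do not carry out the transfer of our results to the lattice.

\subsection{Proof strategy}\label{subsec:strategy}

Draw $\eta_{r_1}$ and $\eta_{r_2}$ on a quantum wedge of weight $\kappa-2$. Each curve alone cuts it into two wedges of known weights. Weights add under conformal welding, so the piece between the curves should be a wedge of weight $w(r_2)-w(r_1)$. To prove this we need to \emph{subtract} weights.

We first weld an extra wedge to the right boundary, so that the region to the right of each curve becomes connected. We then mark a third boundary point and describe the region to the right of $\eta_{r_2}$ in two ways. We can cut along $\eta_{r_2}$ directly, or cut along $\eta_{r_1}$ first. This writes a conformal map of known law as the composition of another map of known law with an independent unknown one. The moments of the Taylor coefficients at the third point then satisfy a triangular system, which determines the unknown law. A third boundary point also appears in the Liouville three-point function used in~\cite{ASY25}.

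For Theorem~\ref{thm:crossing} we discover the boundaries of the crossing clusters one after another, as in~\cite{Wu18,KL22}. Theorem~\ref{thm:main} supplies the missing step, across a thin wall. One estimate for $\SLE_\kappa(\rho_1;\rho_2)$ then shows that each step adds the corresponding wedge weight to~\eqref{eq:total}.

\section{Preliminaries}\label{sec:pre}

\subsection{Flow lines and conformal welding}

For $A,B>0$, let $\bfP(A,B)$ be the law of $\SLE_\kappa(A-2;B-2)$ in $\bbH$ from $0$ to $\infty$, with force points $0^-$ and $0^+$. The curve is simple. It touches $(0,\infty)$ if and only if $B<\frac\kappa2$, and likewise on the left. We let $\bfP(0,B)$ be the curve that traces the left boundary.

The components of the complement of such a curve are its left and right \emph{pockets}. Each pocket has two marked points, the first and last points of its boundary visited by the curve. They split its boundary into an \emph{inner arc}, on the curve, and a \emph{free arc}, on the boundary of the domain.

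More generally, take flow lines from $0$ of angles $\theta_1>\dots>\theta_n$ of a GFF with constant boundary values on each half line. We write $\bfP(W_0,\dots,W_n)$ for their joint law when the $k$th curve has law $\bfP(W_0+\dots+W_{k-1},\,W_k+\dots+W_n)$ for each $k$. Then $W_k=\frac{4-\kappa}{2\pi}(\theta_k-\theta_{k+1})$ for $0<k<n$. For the field in Theorem~\ref{thm:main}, the flow line of angle $\theta(r)$ has law $\bfP(w(r),w(1-r))$.

A quantum wedge of weight $W\ge\frac\kappa2$ is an LQG surface with the topology of $(\bbH,0,\infty)$. For $W<\frac\kappa2$ it is a Poissonian chain of two-pointed disks, called beads. We use wedges only through the following statement.

\begin{proposition}[{\cite[Section 7]{MS16a}, \cite[Theorem 1.2]{DMS14}}]\label{prop:flow}
Let $W_0,\dots,W_n>0$, and sample curves from $\bfP(W_0,\dots,W_n)$.
\begin{enumerate}
\item Given the $k$th curve, the remaining curves are independent in its different pockets. They have law $\bfP(W_0,\dots,W_{k-1})$ in each left pocket and $\bfP(W_k,\dots,W_n)$ in each right pocket.
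\item The conformal welding of independent quantum wedges of weights $W_0,\dots,W_n$ is a quantum wedge of weight $\sum_iW_i$. The interfaces are independent samples from $\bfP(W_0,\dots,W_n)$ in its beads, or a single sample if $\sum_iW_i\ge\frac\kappa2$.
\end{enumerate}
\end{proposition}

We also use the Loewner description of $\bfP(A,B)$. Let $g_t$ be the Loewner maps, $U_t$ the driving function, and $O_t^\rmL\le U_t\le O^\rmR_t$ the force points. With $\beta$ a standard Brownian motion,
\begin{equation}\label{eq:sde}
dU_t=\sqrt\kappa\,d\beta_t+\frac{A-2}{U_t-O^\rmL_t}\,dt+\frac{B-2}{U_t-O_t^\rmR}\,dt,\qquad dO_t^{\rmL}=\frac{2\,dt}{O_t^{\rmL}-U_t},\qquad dO_t^{\rmR}=\frac{2\,dt}{O_t^{\rmR}-U_t}.
\end{equation}

\subsection{CLE percolation}

For a color $S$, let $\eta^S$ be the left boundary of the union of $[0,\infty)$ and the $S$-clusters touching it.

\begin{theorem}[{\cite{MSW17,MSW21}}]\label{thm:MSW}
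Let $S$ be a color and $p=|S|$.
\begin{enumerate}
\item The curve $\eta^S$ has law $\bfP(w(1-p),w(p))$. It is also the right boundary of the union of $(-\infty,0]$ and the $S^c$-clusters touching it. In particular $\eta_r=\eta^{(r,1]}$.
\item Each loop of $\Gamma$ lies in the closure of a pocket of $\eta^S$. Given $\eta^S$, the labeled loops in different pockets are independent. Their law is $\cP^S$ in each right pocket and $\cP^{S^c}$ in each left pocket, where $\cP^S$ is a conformally invariant law on labeled loops in a domain with an inner arc and a free arc.
\item Under $\cP^S$, place the inner arc on the left. This arc is part of the outer boundary of a single $S$-cluster. The rest of that outer boundary is a curve $\zeta$ of law $\bfP(2,w(1-p))$, which is also the left boundary of the $S^c$-clusters touching the free arc. Given $\zeta$, the labeled loops in its right pockets are independent with law $\cP^{S^c}$.
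\end{enumerate}
\end{theorem}

This is the chordal form of~\cite[Theorem 7.2]{MSW17}, with the parameter identified in~\cite{MSW21}; see also~\cite{KL22,LSYZ24}. That theorem says that the outer boundaries of the $S$-clusters and $S^c$-clusters touching $\partial\bbH$ are the two kinds of loops of a boundary conformal loop ensemble $\mathrm{BCLE}_\kappa$. Given these, their interiors are filled independently and in a conformally invariant way. The $\mathrm{BCLE}_\kappa$ is generated by a branching SLE. The curve $\eta^S$ is one branch, and $\zeta$ is the time reversal~\cite{MS16b} of its continuation into a pocket. Given which loops have labels in $S$, the labels are independent and uniform in $S$ or in $S^c$.

Each $\mathrm{BCLE}_\kappa$ loop meets the boundary in a set without isolated points. So when we ask whether a cluster in a pocket touches the free arc, the two endpoints of the arc play no role.

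\section{Conformal welding of the percolation interfaces}\label{sec:weld}

The aim of this section is to prove Theorem~\ref{thm:main}. Section~\ref{subsec:cancel} contains the cancellation lemma, and Section~\ref{subsec:pf-main} applies it to a welded surface.

\subsection{A cancellation lemma}\label{subsec:cancel}

Let $\Omega=\bbC\setminus(-\infty,0]$. Let $\mathcal S$ be the set of injective holomorphic maps $f:\Omega\to\Omega$ with $f(\bar z)=\overline{f(z)}$, $f(1)=1$ and $f'(1)>0$. It is a semigroup under composition. The action of conformal maps on polynomials in their Taylor coefficients is familiar from the work of Bauer and Bernard~\cite{BB04}. We need only that it is triangular.

\begin{lemma}\label{lem:cancel}
Let $f,\phi,\tilde f,\tilde\phi$ be random elements of $\mathcal S$, with $\phi$ independent of $f$ and $\tilde\phi$ independent of $\tilde f$. If $f\overset d=\tilde f$ and $f\circ\phi\overset d=\tilde f\circ\tilde\phi$, then $\phi\overset d=\tilde\phi$.
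\end{lemma}

\begin{proof}
Write $f(1+s)=1+\sum_{n\ge1}a_n(f)s^n$. The coefficients are real. Since $\Omega$ is conformally a disk and $f(1)=1$, each $a_n$ is bounded on $\mathcal S$. Hence the law of $\phi$ is determined by the expectations of the monomials $m=\prod_na_n^{k_n}$.

Define the \emph{level} of $m$ to be $\sum_n(n-1)k_n$. We have
\[
a_n(f\circ\phi)=a_1(f)\,a_n(\phi)+\sum_{j=2}^na_j(f)\sum_{n_1+\dots+n_j=n}a_{n_1}(\phi)\cdots a_{n_j}(\phi),
\]
and each product in the inner sum has level $n-j<n-1$. Therefore
\[
m(f\circ\phi)=a_1(f)^{\sum_nk_n}\,m(\phi)+\sum_iq_i(f)\,m_i(\phi).
\]
Here the sum is finite, the $q_i$ are polynomials in the coefficients, and the $m_i$ are monomials of strictly lower level than $m$. Take expectations and use independence. Since $\bbE[a_1(f)^k]>0$ for all $k$, induction on the level shows that $\bbE[m(\phi)]$ is determined by the laws of $f$ and $f\circ\phi$.
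\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:pf-main}

Fix $0<r_1<r_2<1$, and write $v_i=w(r_i)$.

\begin{lemma}\label{lem:kernels}
There are conformally invariant laws $\mathcal K^\rmR$ and $\mathcal K^\rmL$ on curves in a two-pointed domain with the following properties. Given $\eta_{r_1}$ and the labeled loops on its left, $\eta_{r_2}$ is the concatenation of independent samples from $\mathcal K^\rmR$ in the right pockets of $\eta_{r_1}$. Given $\eta_{r_2}$ and the labeled loops on its right, $\eta_{r_1}$ is the concatenation of independent samples from $\mathcal K^\rmL$ in the left pockets of $\eta_{r_2}$.
\end{lemma}

\begin{proof}
An $(r_2,1]$-cluster touching $(0,\infty)$ is contained in an $(r_1,1]$-cluster touching $(0,\infty)$. Hence it lies in the closure of one right pocket of $\eta_{r_1}$. So inside each such pocket, $\eta_{r_2}$ is the left boundary of the $(r_2,1]$-clusters of that pocket which touch its free arc. This is a conformally invariant function of the labeled loops in the pocket, and the first claim follows from Theorem~\ref{thm:MSW}(2).

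For the second claim, argue in the same way with the $[0,r_1]$-clusters touching $(-\infty,0)$.
\end{proof}

\begin{proposition}\label{prop:pair}
The pair $(\eta_{r_1},\eta_{r_2})$ has law $\bfP(v_1,v_2-v_1,\kappa-2-v_2)$. In particular $\mathcal K^\rmR=\bfP(v_2-v_1,\kappa-2-v_2)$.
\end{proposition}

\begin{proof}
Take a quantum wedge of weight $\kappa-2$, which is a chain of beads because $\kappa-2<\frac\kappa2$. Draw an independent copy of $(\eta_{r_1},\eta_{r_2})$ in each bead, and call the concatenated curves $(\wh\eta_1,\wh\eta_2)$. Weld an independent wedge of weight $2$ to the right boundary, and embed the resulting wedge of weight $\kappa$ in $(\bbH,0,\infty)$.

By Proposition~\ref{prop:flow}(2), the seam $\xi$ has law $\bfP(\kappa-2,2)$. Its left pockets are the beads. By conformal invariance, given $\xi$ they carry independent copies of $(\eta_{r_1},\eta_{r_2})$. Theorem~\ref{thm:MSW}(1) and Proposition~\ref{prop:flow}(1) now show that
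\begin{equation}\label{eq:padded}
(\wh\eta_i,\xi)\ \text{ has law }\ \bfP(v_i,\kappa-2-v_i,2),\qquad i=1,2.
\end{equation}
In particular $\wh\eta_i$ has law $\bfP(v_i,\kappa-v_i)$. As $\kappa-v_i>2$, it does not touch $(0,\infty)$ and has a single right pocket $H_i$. Let $f_i:\bbH\to H_i$ be the conformal map fixing $0,1,\infty$. By Schwarz reflection across $(0,\infty)$, it is an element of $\mathcal S$.

We now describe $f_2$ in a second way. By~\eqref{eq:padded} and Proposition~\ref{prop:flow}(1), the curve $f_1^{-1}(\xi)$ has law $\bfP(\kappa-2-v_1,2)$ and is independent of $\wh\eta_1$. The components between $\wh\eta_1$ and $\xi$ are the right pockets of $\wh\eta_1$ inside the beads. So by Lemma~\ref{lem:kernels}, given $\wh\eta_1$ and $\xi$, the curve $f_1^{-1}(\wh\eta_2)$ is obtained by sampling from $\mathcal K^\rmR$ independently in the left pockets of $f_1^{-1}(\xi)$. Hence $f_1^{-1}(\wh\eta_2)$ is independent of $f_1$. Equivalently,
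\[
f_2=f_1\circ\phi,\qquad\text{where }\phi=f_1^{-1}\circ f_2\in\mathcal S\text{ is independent of }f_1.
\]

Next sample a pair of curves from $\bfP(v_1,v_2-v_1,\kappa-v_2)$, and define $\tilde f_1,\tilde f_2,\tilde\phi$ from it in the same way. By Proposition~\ref{prop:flow}(1), $\tilde\phi$ is independent of $\tilde f_1$. Moreover $\tilde f_i\overset d=f_i$ for $i=1,2$, since the marginal laws of the curves agree. Lemma~\ref{lem:cancel} gives $\phi\overset d=\tilde\phi$, and so $(f_1,f_2)\overset d=(\tilde f_1,\tilde f_2)$. The map $f_i$ determines the curve $\wh\eta_i$. We conclude that
\begin{equation}\label{eq:hat-pair}
(\wh\eta_1,\wh\eta_2)\ \text{ has law }\ \bfP(v_1,v_2-v_1,\kappa-v_2).
\end{equation}

It remains to remove the extra wedge. The left pockets of $\wh\eta_2$ in $\bbH$ are exactly its left pockets inside the beads. By Lemma~\ref{lem:kernels}, given $\wh\eta_2$, the curve $\wh\eta_1$ has law $\mathcal K^\rmL$ in each of them. Comparing with~\eqref{eq:hat-pair} gives $\mathcal K^\rmL=\bfP(v_1,v_2-v_1)$. Together with the marginal law of $\eta_{r_2}$ and Proposition~\ref{prop:flow}(1), this identifies the law of $(\eta_{r_1},\eta_{r_2})$. The formula for $\mathcal K^\rmR$ follows by conditioning on $\eta_{r_1}$.
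\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The curves $\eta_{r_1},\dots,\eta_{r_{k-1}}$ are determined by $\eta_{r_k}$ and the labeled loops on its left. So by Lemma~\ref{lem:kernels}, the sequence $(\eta_{r_k})_k$ is a Markov chain. By Proposition~\ref{prop:pair} and Proposition~\ref{prop:flow}(1), it has the same initial law and transition kernels as the sequence of flow lines. The statement about wedges then follows from Proposition~\ref{prop:flow}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Consider two flow lines whose angles differ by $\frac{2\pi}{4-\kappa}(\rho+2)$, where $\rho\in(-2,\frac\kappa2-2)$. By~\cite[Theorem 1.5]{MW17}, their intersection in $\bbH$, if nonempty, a.s.\ has dimension $2-\frac1{2\kappa}(\rho+\frac\kappa2+2)(\rho-\frac\kappa2+6)$. By Theorem~\ref{thm:main} this applies with $\rho=g-2$. Since $g<\frac\kappa2$, the curve $\eta_{r_2}$ touches the inner arc of each right pocket of $\eta_{r_1}$ away from its endpoints. So the intersection in $\bbH$ is nonempty.
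\end{proof}

The following consequence describes a thin wall.

\begin{corollary}\label{cor:thin}
Let $S,T$ be disjoint colors and $g=\kappa-2-w(|S|)-w(|T|)$. Under $\cP^{S^c}$, with the inner arc on the left, the left boundary of the $T$-clusters touching the free arc has law $\bfP(g,w(|T|))$. Given this curve, the labeled loops in its right pockets are independent with law $\cP^T$.
\end{corollary}

\begin{proof}
After a measure-preserving change of labels, we may assume $S=[0,r_1]$ and $T=(r_2,1]$ with $r_1\le r_2$. Then $\cP^{S^c}$ is the law in a right pocket of $\eta_{r_1}$, and the curve in question is the part of $\eta_{r_2}$ in that pocket. If $r_1<r_2$, its law is given by Proposition~\ref{prop:pair}. If $r_1=r_2$, it is the inner arc and $g=0$. The last claim follows from Theorem~\ref{thm:MSW}(2) for $T$, because $\eta_{r_1}$ is determined by $\eta_{r_2}$ and the labeled loops on its left.
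\end{proof}

\section{The domain wall exponents}\label{sec:exp}

In Section~\ref{subsec:decomp} we write $P$ as a composition of one-curve operators. We estimate these operators in Section~\ref{subsec:step} and derive the formula in Section~\ref{subsec:formula}.

\subsection{The decomposition into cluster boundaries}\label{subsec:decomp}

Let $A\ge0$ and $B\in(0,\kappa-2)$, and sample a curve from $\bfP(A,B)$. For $0<a<b$, let $E$ be the event that $[a,b]$ lies in the interior of the free arc $[x,y]$ of one right pocket. On $E$, let $\psi$ be a conformal map from this pocket to $\bbH$ with $\psi(x)=0$ and $\psi(y)=\infty$. Set $z'=\psi(a)/\psi(b)$. For a function $F\ge0$ on $(0,1)$, define
\[
(\mathcal T_{A,B}F)(z)=\bbE[\mathbf 1_E\,F(z')],\qquad z=a/b.
\]
By reflection, $\psi^{-1}$ is a holomorphic self-map of $\Omega$. The hyperbolic metric of $\Omega$ on $(0,\infty)$ is a multiple of $dt/t$, so the Schwarz--Pick lemma gives
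\begin{equation}\label{eq:schwarz}
D_t:=\frac{t\,\psi'(t)}{\psi(t)}\ge1\quad\text{for }t\in(x,y),\qquad\text{and hence}\qquad z'\le z.
\end{equation}

In the setting of Theorem~\ref{thm:crossing}, write $\bar w_i=\kappa-2-w_i=w(1-|S_i|)$.

\begin{proposition}\label{prop:decomp}
Define $F_\ell=1$ and, for $i=\ell-1,\dots,1$,
\[
G_i=\mathcal T_{g_i,w_{i+1}}F_{i+1},\qquad F_i=\mathcal T_{2,\bar w_i}G_i .
\]
Then $P=\mathcal T_{\bar w_1,w_1}F_1$.
\end{proposition}

\begin{proof}
The event defining $P$ holds if and only if the following search succeeds. Let $K_1$ be the first crossing $S_1$-cluster, and let $K_{i+1}$ be the first crossing $S_{i+1}$-cluster after $K_i$.

Work in $\bbH$ with inner arc $(-\infty,0)$. Let $F_i(z)$ be the probability under $\cP^{S_i}$ that crossing clusters of colors $S_{i+1},\dots,S_\ell$ occur in order after the $S_i$-cluster along the inner arc. Let $G_i(z)$ be the probability under $\cP^{S_i^c}$ that crossing clusters of these colors occur in order. We check that these functions satisfy the stated relations.

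\emph{The first cluster.} A crossing $S_1$-cluster keeps $\eta^{S_1}$ away from $[a,b]$. Conversely, suppose that $E$ holds for $\eta^{S_1}$. By Theorem~\ref{thm:MSW}(3), the inner arc of the pocket bounds an $S_1$-cluster touching $x\in(0,a)$ and $y\in(b,\infty)$. This cluster is $K_1$, and all later crossing clusters lie in the pocket. Theorem~\ref{thm:MSW}(1) and (2) give $P=\mathcal T_{\bar w_1,w_1}F_1$.

\emph{Across a cluster.} Under $\cP^{S_i}$, let $\zeta$ be the far boundary of $K_i$. A later crossing cluster must lie in a right pocket of $\zeta$ whose free arc contains $[a,b]$. Theorem~\ref{thm:MSW}(3) gives $F_i=\mathcal T_{2,\bar w_i}G_i$.

\emph{Across a wall.} Under $\cP^{S_i^c}$, consider the left boundary of the $S_{i+1}$-clusters touching the free arc. If $S_{i+1}=S_i$, it has law $\bfP(2,w_{i+1})$, by Theorem~\ref{thm:MSW}(3) applied to $S_i^c$. If $S_{i+1}$ is disjoint from $S_i$, it has law $\bfP(g_i,w_{i+1})$ by Corollary~\ref{cor:thin}. In both cases its right pockets have law $\cP^{S_{i+1}}$. As for the first cluster, $K_{i+1}$ exists exactly when $E$ holds for this curve, and it then runs along the inner arc of the pocket. Thus $G_i=\mathcal T_{g_i,w_{i+1}}F_{i+1}$.
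\end{proof}

\subsection{The estimate for one curve}\label{subsec:step}

\begin{proposition}\label{prop:step}
Let $A\ge0$, $B\in(0,\kappa-2)$ and $V\ge\kappa-B$. If $F(z)\asymp z^{h(V)-h(B)}$ on $(0,\frac12]$, then
\[
(\mathcal T_{A,B}F)(z)\asymp z^{h(A+V)-h(A+B)}\qquad\text{on }(0,\tfrac12].
\]
\end{proposition}

If $A=0$ then $z'=z$ and there is nothing to prove, so assume $A>0$. Put $\nu=V-B$ and
\begin{equation}\label{eq:lambda}
\lambda=h(V)-h(B)=\frac{\nu(\nu+2B-\kappa)}{4\kappa},\qquad u=h(A+V)-h(A+B)=\lambda+\frac{\nu A}{2\kappa}.
\end{equation}
Note that $\nu\ge\kappa-2B>4-\kappa$, so $\lambda\ge0$. Since $z'\le z$, it suffices to prove $\bbE[\mathbf 1_E(z')^\lambda]\asymp z^u$ for $z\le\frac12$. The two bounds are Lemmas~\ref{lem:upper} and~\ref{lem:lower}. Both use local martingales of Schramm and Wilson~\cite{SW05}, which can be checked from~\eqref{eq:sde} by It\^o's formula.

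\begin{lemma}\label{lem:upper}
We have $\bbE[\mathbf 1_E(z')^\lambda]\le z^u(1-z)^{-\nu^2/(2\kappa)}$.
\end{lemma}

\begin{proof}
Let $h_\pm=\frac{\nu(\nu\pm(4-\kappa))}{4\kappa}$. Both numbers are positive, and $h_++h_-=\frac{\nu^2}{2\kappa}$. Write $R_t(v)=\frac{g_t(a)-v}{g_t(b)-v}$. Until the time $T$ at which $a$ is swallowed,
\[
M_t=\frac{(a\,g_t'(a))^{h_+}\,(b\,g_t'(b))^{h_-}}{(g_t(b)-g_t(a))^{\nu^2/(2\kappa)}}\;R_t(U_t)^{\frac\nu\kappa}\,R_t(O_t^\rmL)^{\frac{\nu(A-2)}{2\kappa}}\,R_t(O_t^\rmR)^{\frac{\nu(B-2)}{2\kappa}}
\]
is a positive local martingale. It is the one that adds force points of weights $\nu$ at $a$ and $-\nu$ at $b$. By~\eqref{eq:lambda},
\[
M_0=z^{h_++\frac{\nu(A+B-2)}{2\kappa}}(1-z)^{-\frac{\nu^2}{2\kappa}}=z^u(1-z)^{-\frac{\nu^2}{2\kappa}}.
\]

On $E$, the curve closes the pocket at $y$ at time $T$, and $O_t^\rmR=g_t(x)$ for $t$ close to $T$. By Carath\'eodory convergence, as $t\uparrow T$ the maps $(g_t-O_t^\rmR)/(g_t(b)-O_t^\rmR)$ converge to $\psi/\psi(b)$, together with their derivatives at $a$ and $b$. The image of the tip tends to $\infty$. Hence $R_t(U_t)\to1$, $R_t(O_t^\rmL)\to1$ and $R_t(O_t^\rmR)\to z'$. Since $h_++\frac{\nu(B-2)}{2\kappa}=\lambda$, we obtain
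\[
\lim_{t\uparrow T}M_t=D_a^{h_+}D_b^{h_-}\,(z')^\lambda\,(1-z')^{-\frac{\nu^2}{2\kappa}}\ \ge\ (z')^\lambda\qquad\text{on }E,
\]
where the inequality uses~\eqref{eq:schwarz}. Fatou's lemma completes the proof.
\end{proof}

\begin{lemma}\label{lem:lower}
There is $c>0$ such that $\bbE[\mathbf 1_E(z')^\lambda]\ge cz^u$ for all $z\in(0,1)$.
\end{lemma}

\begin{proof}
Below, $c$ denotes positive constants that do not depend on $a$ and $b$. Set $\Sigma_t=O_t^\rmR-O_t^\rmL$ and $\Theta_t=(O_t^\rmR-U_t)/\Sigma_t$. The process $\Sigma$ increases continuously from $0$ to $\infty$. By~\eqref{eq:sde}, in the time $s=\log\Sigma$ the process $\Theta$ is a Jacobi diffusion:
\begin{equation}\label{eq:jacobi}
d\Theta=\tfrac12\big(B(1-\Theta)-A\Theta\big)\,ds+\sqrt{\tfrac\kappa2\,\Theta(1-\Theta)}\;d\tilde\beta_s .
\end{equation}
By scale invariance it is stationary. Its law at each fixed $s$ is therefore $\pi_B=\mathrm{Beta}(\frac{2B}\kappa,\frac{2A}\kappa)$. Define $\pi_V$ in the same way with $V$ in place of $B$.

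\emph{Closing the pocket.} For $\vartheta\in(0,1)$, consider an $\SLE_\kappa(A-2;B-2)$ started from $-\vartheta$ with force points at $-1$ and $0$. Since $\frac\kappa2-4<B-2<\frac\kappa2-2$, it a.s.\ hits $(0,\infty)$ and does not hit $0$; see~\cite[Lemma 15]{Dub09}. Let $\Phi_\eps(\vartheta)$ be the probability that it stays at distance more than $\eps$ from $0$. Then $\Phi_\eps\uparrow1$ as $\eps\downarrow0$. Fix $\eps\in(0,1)$ with $\int\Phi_\eps\,d\pi_V>0$.

Let $\tau_0$ and $\tau_1$ be the times at which $\Sigma$ equals $a/10$ and $R:=2b/\eps$. Define
\[
N=\{\Theta>0\text{ on }[\tau_0,\tau_1]\},\qquad J_t=\exp\Big(-\int_{\tau_0}^t\frac{2\,dv}{(O_v^\rmR-U_v)^2}\Big).
\]
The diameter of the hull at time $t$ is at most $\Sigma_t$. So at time $\tau_0$ the hull lies in the disk of radius $a/10$ about $0$. Comparison with this half disk gives
\[
g_{\tau_0}(a)-O^\rmR_{\tau_0}\ge g_{\tau_0}(a)-g_{\tau_0}(a/2)\ge a/4 .
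\]
On $N$, the derivative of $g_{\tau_1}\circ g_{\tau_0}^{-1}$ is increasing on $[O_{\tau_0}^\rmR,\infty)$ and equals $J_{\tau_1}$ at the left endpoint. Also $g_{\tau_1}'\le1$ on the real line to the right of the hull. Thus on $N$,
\begin{equation}\label{eq:ab}
g_{\tau_1}(a)-O^\rmR_{\tau_1}\ge\tfrac a4\,J_{\tau_1},\qquad g_{\tau_1}(b)-O_{\tau_1}^\rmR\le b=\tfrac12\eps R .
\end{equation}

Condition on the curve up to time $\tau_1$, and assume $N$. With probability $\Phi_\eps(\Theta_{\tau_1})$, the image under $g_{\tau_1}$ of the rest of the curve avoids the disk of radius $\eps R$ about $O^\rmR_{\tau_1}$. In that case $E$ holds. Moreover $\psi\circ g_{\tau_1}^{-1}$ extends by reflection to a univalent map on this disk, and it vanishes at the center. Koebe's distortion theorem and~\eqref{eq:ab} give $z'\ge c\,zJ_{\tau_1}$. Therefore
\begin{equation}\label{eq:reduce}
\bbE[\mathbf 1_E(z')^\lambda]\ge c\,z^\lambda\,\bbE\big[\mathbf 1_N\,J_{\tau_1}^\lambda\,\Phi_\eps(\Theta_{\tau_1})\big].
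\end{equation}

\emph{Changing the weight from $B$ to $V$.} From time $\tau_0$ until $\Theta$ hits $0$, the process
\[
J_t^\lambda\,(O_t^\rmR-U_t)^{\frac\nu\kappa}\,\Sigma_t^{\frac{\nu(A-2)}{2\kappa}}=J_t^\lambda\,\Theta_t^{\frac\nu\kappa}\,\Sigma_t^{\frac{\nu A}{2\kappa}}
\]
is a local martingale. Weighting by it replaces $B$ by $V$ in~\eqref{eq:sde} and~\eqref{eq:jacobi}. Since $V>\frac\kappa2$, the weighted diffusion never hits $0$. Let $\bbE^V_\vartheta$ denote expectation for this diffusion started from $\vartheta$ and run for time $\log(10R/a)$. Girsanov's theorem gives
\[
\bbE\big[\mathbf 1_N\,J_{\tau_1}^\lambda\,\Theta_{\tau_1}^{\nu/\kappa}\,\Phi_\eps(\Theta_{\tau_1})\big]
=\Big(\frac a{10R}\Big)^{\frac{\nu A}{2\kappa}}\int\vartheta^{\nu/\kappa}\,\bbE^V_\vartheta[\Phi_\eps(\Theta)]\,\pi_B(d\vartheta).
\]
The measure $\pi_V$ is proportional to $\vartheta^{2\nu/\kappa}\pi_B(d\vartheta)$, so $\vartheta^{\nu/\kappa}\pi_B(d\vartheta)\ge c\,\pi_V(d\vartheta)$. It is also stationary for the weighted diffusion. Hence the integral is at least $c\int\Phi_\eps\,d\pi_V>0$.

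Since $\Theta\le1$ and $a/R=\eps z/2$, the right side of~\eqref{eq:reduce} is at least $c\,z^{\lambda+\nu A/(2\kappa)}=c\,z^u$.
\end{proof}

\subsection{The formula for the exponent}\label{subsec:formula}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
We use the symmetry $h(X)=h(\kappa-X)$ throughout. Define
\[
V_\ell=\kappa-w_\ell,\qquad V_i=V_{i+1}+g_i+2\quad\text{for }i<\ell .
\]
We show by downward induction on $i$ that
\begin{equation}\label{eq:induct}
V_i\ge\kappa-w_i\qquad\text{and}\qquad F_i(z)\asymp z^{h(V_i)-h(w_i)} .
\end{equation}
This holds for $i=\ell$, since $F_\ell=1$ and $h(V_\ell)=h(w_\ell)$.

Assume it for $i+1$. For a thin wall $g_i+w_{i+1}=\bar w_i$, and for a thick wall $g_i+w_{i+1}=\kappa-\bar w_i$. In both cases $h(g_i+w_{i+1})=h(\bar w_i)$. So Proposition~\ref{prop:step}, with $(A,B,V)=(g_i,w_{i+1},V_{i+1})$, gives
\[
G_i(z)\asymp z^{h(g_i+V_{i+1})-h(\bar w_i)} .
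\]

To apply Proposition~\ref{prop:step} again we need $g_i+V_{i+1}\ge\kappa-\bar w_i=2+w_i$. By~\eqref{eq:induct} for $i+1$,
\[
g_i+V_{i+1}-(2+w_i)\ \ge\ g_i+(\kappa-2-w_i-w_{i+1}).
\]
For a thin wall the right side equals $2g_i$. This is nonnegative because $|S_i|+|S_{i+1}|\le1$. For a thick wall it equals $\kappa-2w_i$, which is positive.

We may therefore take $(A,B,V)=(2,\bar w_i,g_i+V_{i+1})$. Since $2+\bar w_i=\kappa-w_i$, this gives $F_i(z)\asymp z^{h(V_i)-h(w_i)}$. Also $V_i\ge4>\kappa-w_i$. This proves~\eqref{eq:induct}.

Finally, apply Proposition~\ref{prop:step} with $(A,B,V)=(\bar w_1,w_1,V_1)$. Since $h(\bar w_1+w_1)=h(\kappa-2)=0$, Proposition~\ref{prop:decomp} yields $P(z)\asymp z^{h(\bar w_1+V_1)}$. The weight $\bar w_1+V_1$ is the number $W$ in~\eqref{eq:total}.
\end{proof}

\begin{thebibliography}{MSW21}
\small

\bibitem[ASY25]{ASY25} M. Ang, X. Sun and P. Yu. The $p$-$\theta$ relation in mating of trees and its application to skew Brownian permutons. arXiv:2510.13683, 2025.

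\bibitem[BB04]{BB04} M. Bauer and D. Bernard. Conformal transformations and the SLE partition function martingale. \emph{Ann. Henri Poincar\'e} 5, 2004.

\bibitem[DJS10a]{DJS10a} J. Dubail, J. L. Jacobsen and H. Saleur. Critical exponents of domain walls in the two-dimensional Potts model. \emph{J. Phys. A} 43, 482002, 2010.

\bibitem[DJS10b]{DJS10b} J. Dubail, J. L. Jacobsen and H. Saleur. Bulk and boundary critical behaviour of thin and thick domain walls in the two-dimensional Potts model. \emph{J. Stat. Mech.}, P12026, 2010.

\bibitem[DMS21]{DMS14} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.

\bibitem[Dub09]{Dub09} J. Dub\'edat. Duality of Schramm--Loewner evolutions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42, 2009.

\bibitem[KL22]{KL22} L. K\"ohler-Schindler and M. Lehmkuehler. The fuzzy Potts model in the plane: scaling limits and arm exponents. arXiv:2209.12529, 2022.

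\bibitem[LSYZ24]{LSYZ24} H. Liu, X. Sun, P. Yu and Z. Zhuang. The bulk one-arm exponent for the $\CLE_{\kappa'}$ percolations. arXiv:2410.12724, 2024.

\bibitem[MS16a]{MS16a} J. Miller and S. Sheffield. Imaginary geometry I: interacting SLEs. \emph{Probab. Theory Related Fields} 164, 2016.

\bibitem[MS16b]{MS16b} J. Miller and S. Sheffield. Imaginary geometry II: reversibility of $\SLE_\kappa(\rho_1;\rho_2)$ for $\kappa\in(0,4)$. \emph{Ann. Probab.} 44, 2016.

\bibitem[MSW17]{MSW17} J. Miller, S. Sheffield and W. Werner. CLE percolations. \emph{Forum Math. Pi} 5, e4, 2017.

\bibitem[MSW21]{MSW21} J. Miller, S. Sheffield and W. Werner. Non-simple conformal loop ensembles on Liouville quantum gravity and the law of CLE percolation interfaces. \emph{Probab. Theory Related Fields} 181, 2021.

\bibitem[MW17]{MW17} J. Miller and H. Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167, 2017.

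\bibitem[Ope26]{OAI26} OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint, github.com/openai/math, 2026.

\bibitem[SW05]{SW05} O. Schramm and D. B. Wilson. SLE coordinate changes. \emph{New York J. Math.} 11, 2005.

\bibitem[Wu18]{Wu18} H. Wu. Alternating arm exponents for the critical planar Ising model. \emph{Ann. Probab.} 46, 2018.

\end{thebibliography}
\end{document}
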